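\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}\newcommand{\T}{\mathbf T}
\newcommand{\Oo}{\mathcal O}\newcommand{\mH}{\mathcal H}\newcommand{\mS}{\mathcal S}
\newcommand{\mA}{\mathcal A}\newcommand{\mC}{\mathcal C}\newcommand{\mP}{\mathcal P}
\newcommand{\mW}{\mathcal W}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}\newcommand{\bs}{\backslash}\newcommand{\ov}{\overline}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
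\DeclareMathOperator{\PGSp}{PGSp}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Eisenstein congruences over function fields]{Poincar\'e series and Eisenstein congruences for split groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split adjoint group over a global function field, and let $\pi$ be a generic cusp form of tame level on a maximal Levi subgroup $M$. Under two conditions on the residual Galois representation of $\pi$, we construct congruences between the representation induced from $\pi$ and generic cusp forms on $G$ of the same level. When $M$ is of type $A$, their total depth is at least the smaller of the valuations of the Langlands--Shahidi values $L^S(1,\pi,r)$ and $L^S(1,\pi,r^\vee)$. For other $M$ the same bound holds up to a correction term defined on $M$ alone. This proves a function field analogue of the conjecture of Bergstr\"om and Dummigan for all maximal Levi subgroups of type $A$. It includes Harder's congruence for $\PGSp_4$ and the symmetric cube congruence for $G_2$. We also prove a converse.
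\end{abstract}

\maketitle

\section{Introduction}

In 2003 Harder \cite{Har08} predicted that a large prime dividing a critical $L$-value of an elliptic cusp form is the modulus of a congruence between that form and a Siegel cusp form of degree two. Similar congruences were later found experimentally in degree three \cite{BFG} and for orthogonal groups \cite{BDM}. Bergstr\"om and Dummigan \cite{BD} proposed a conjecture for every split reductive group $G$ over $\Q$. Let $\pi$ be a cuspidal representation of a maximal Levi subgroup $M$. They predict that a large prime dividing one of the $L$-values in the constant term of the Eisenstein series of $\pi$ gives a congruence between this series and a cusp form on $G$. Instances of Harder's conjecture have been proved by Chenevier and Lannes \cite{CL} and by Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{ACIKY}. The general conjecture is open.

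The same problem arises over a function field $F$. For $\PGL_2$, Mazur's theory of the Eisenstein ideal \cite{Maz} has been carried over by P\'al \cite{Pal} and by Papikian and Wei \cite{PW}. For $\GL_n$ one can lift a reducible Galois representation to an irreducible one and then apply the theorem of L.~Lafforgue \cite{Laf02}. Fakhruddin, Khare and Patrikis \cite{FKP} do this, allowing auxiliary ramification. For a general group this route would require an automorphy theorem, and to our knowledge no criterion in terms of $L$-values has been available.

In this paper we prove such a criterion for all split adjoint groups over $F$. Let $S$ be a finite set of places at which tame level is allowed. Let $r$ be the representation of the dual group $\hat M$ on the nilradical of the dual parabolic. Write $\T$ for the Hecke algebra of generic cusp forms on $G$ and $I_\pi$ for the Eisenstein ideal of $\pi$. Under Assumption \ref{ass} on the residual Galois representation, Theorem \ref{main} states that
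\[
\length \T/I_\pi\ \ge\ \min\bigl(\val L^S(1,\pi,r),\ \val L^S(1,\pi,r^\vee)\bigr)-e(\pi).
\]
The integer $e(\pi)\ge0$ is defined in terms of forms on $M$. We show that it vanishes when $M$ is of type $A$ (Proposition \ref{typeA}). This covers the Levi subgroups in Harder's conjecture, in the Eisenstein congruences of \cite{BFG}, in the triple product congruence of \cite{BDM}, and in both congruences for $G_2$. No auxiliary $L$-value is assumed to be a unit, and $\pi$ may be congruent to other cusp forms on $M$.

Two $L$-values occur here, whereas only one occurs in \cite{BD}. Proposition \ref{converse} shows that both are needed. The second one often has a trivial zero, coming from a place in $S$ that plays the role of the archimedean place. For example, let $E/F$ be a semistable elliptic curve with a split multiplicative place. Then a suitable prime dividing $L^S(E,3)$ is the modulus of a congruence
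\[
\Pi(T_v)\equiv 1+q_v\,a_v(E)+q_v^3\qquad(v\notin S)
\]
with a generic cusp form $\Pi$ on $\PGSp_4$ (Corollary \ref{examples}).

The method is as follows. Over $F$ the Poincar\'e series attached to a Whittaker character has compact support and integral values. Hence the Whittaker coefficients of all its Hecke translates are integral. We expand these coefficients spectrally, as in the formulas of Petersson and Kuznetsov. By the Casselman--Shalika formula, the twists $\pi_z$ of $\pi$ contribute the integral of $1/L^S(1,\pi_z,r)L^S(1,\pi_z,r^\vee)$ over a circle. By Deligne's theorem this circle separates the zeros of the two $L$-functions. If a zero inside is $\ell$-adically close to a zero outside, the integral has a denominator. Once the other Eisenstein series have been removed, only cusp forms can cancel it. Deducing congruences from the denominators of a spectral decomposition is a classical device; see for instance \cite{Hida}. To isolate $\pi$ by a Hecke operator on $G$ we use an idempotent in the group algebra of the Galois group, as Klosin does for Maass lifts in \cite[\S6.3]{Klo}.

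We prove nothing over number fields. We also do not prescribe the local components of the cusp form at $S$ beyond their level, and we do not prove that it is tempered.

Section \ref{sec2} fixes notation and hypotheses. In section \ref{sec3} we compare the completed Hecke algebras of $G$ and $M$. Section \ref{sec4} treats Poincar\'e series and the invariant $e(\pi)$, and section \ref{sec5} contains the inner product formula. The congruence is proved in section \ref{sec6} and its converse in section \ref{sec7}.

\section{Notation and terminology}\label{sec2}

\subsection{Function fields and coefficients}
Let $C$ be a smooth projective geometrically connected curve over $\F_q$, of characteristic $p$, with function field $F$ and adele ring $\A$. For a place $v$ we write $F_v$, $O_v$, $k_v$ and $q_v=\#k_v$ as usual. The degree of an idele is defined by $|y|=q^{-\deg y}$. Fix a finite set $S$ of places, possibly empty. Put $\Gamma=\pi_1(C\smallsetminus S)$, and let $\Fr_v$ denote a geometric Frobenius.

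Fix a prime $\ell\neq p$ and an isomorphism $\ov\Q_\ell\cong\C$, by which we identify the two fields. Let $\Oo$ be the ring of integers of a finite extension of $\Q_\ell$ containing $\mu_p$ and $\sqrt q$. We take it large enough to contain any finite set of integers of $\ov\Q_\ell$ that we meet. Let $\varpi$ be a uniformizer, $k=\Oo/\varpi$, and $\val(\varpi)=1$. Congruences are modulo the maximal ideal of $\ov\Z_\ell$ unless stated otherwise. For $z\in\C$, $|z|$ is the complex absolute value.

\subsection{The group}
Let $G$ be a split adjoint semisimple group with a pinning. Denote the Borel subgroup by $TU$, the simple roots by $\Delta$, and the Weyl group by $W$. We assume throughout that $\ell\nmid\#W$.

Fix $\alpha\in\Delta$. Let $P=MN$ be the corresponding maximal parabolic and $Q=MN^-$ its opposite, and put $U_M=U\cap M$. The center $Z$ of $M$ is identified with $\mathbf G_m$ by $\alpha$. Let $\xi$ be the generator of the character group of $M$ whose restriction to $Z$ is $y\mapsto y^m$ with $m>0$. The integer $m$ divides the order of the center of the simply connected cover of $M_{\rm der}$, so $\ell\nmid 2m$. For $x\in M(\A)$ put $d(x)=\deg\xi(x)$. Fix $a\in Z(\A)$ of degree one and trivial at $S$. Then $d(a)=m$.

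Let $\psi$ be the nondegenerate character of $U(F)\bs U(\A)$ defined by the pinning and a nontrivial character of $F\bs\A$. Since $G$ is adjoint, we can choose a $T(\A)$-conjugate $G^0=\prod G^0_v$ of $\prod G(O_v)$ with the following property. On each simple root group $U_\beta(F_v)$, the conductor of $\psi$ is $U_\beta(F_v)\cap G^0_v$ if $v\notin S$, and the first congruence subgroup of this group if $v\in S$. From now on all integral structures refer to $G^0$.

Put $K_v=G_v^0$ for $v\notin S$. For $v\in S$ let $K_v\subset G^0_v$ be the preimage of $U(k_v)$. Then $\psi$ defines a character $\psi_K$ of $K=\prod K_v$, through $\prod_{v\in S}U(k_v)$. Put $K_M=K\cap M(\A)$.

The dual group $\hat G\supset\hat M\supset\hat T$ is simply connected, and the coroots of $G$ are its roots. Let $r=\bigoplus_{i\geq1} r_i$ be the representation of $\hat M$ on $\operatorname{Lie}\hat N$, graded by the coefficient of $\alpha^\vee$. For $\beta\in\Delta$ let $V_\beta$ be the Weyl module of $\hat G$ whose highest weight is the fundamental weight $\omega_\beta$. Let $V^0_\beta$ be the sum of the weight spaces whose weight $\mu$ is such that $\omega_\beta-\mu$ does not involve $\alpha^\vee$. It has the character of the Weyl module of $\hat M$ of highest weight $\omega_\beta$, and $V_\alpha^0$ is one-dimensional. Therefore the characters of the $V_\beta^0$, together with $\omega_\alpha^{-1}$, generate $\Z[\hat T]^{W_M}$.

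Let $b$ be the largest coefficient of $\alpha^\vee$ in $\omega_\beta-\mu$, over all $\beta$ and all weights $\mu$ of $V_\beta$. Note that $r_i=0$ for $i>b$.

\subsection{Automorphic forms and Hecke algebras}\label{forms}
Let $\mA_G$ be the space of functions $f:G(F)\bs G(\A)\to\C$ with $f(g\kappa)=\psi_K(\kappa)f(g)$ for $\kappa\in K$. Define $\mA_M$ in the same way on $M(F)a^\Z\bs M(\A)$, and let $\mS\subset\mA_M$ be the subspace of cusp forms. In both spaces the cusp forms have compact support and form a finite-dimensional subspace \cite{Har74}.

For a standard Levi subgroup $L$, let $\mH_L$ be the spherical Hecke algebra of $L$ outside $S$ with coefficients in $\Oo$, and put $\mH=\mH_G$. The normalized Satake transform makes $\mH$ a subalgebra of $\mH_L$. An \emph{eigensystem} on $L$ is a homomorphism $\mH_L\to\C$ that occurs in the cusp forms on $L$ unramified outside $S$.

Let $\tau$ be an eigensystem with central character of finite order. Its twists by the characters of the lattice $L(\A)/L(\A)^1$ form a \emph{family}, that is, a homomorphism $\mH_L\to\Oo[z_1^{\pm1},\dots,z_j^{\pm1}]$. The members with all $z_i\in\ov\Z_\ell^\times$ are called \emph{integral}. The Laurent ring is finite over the image of $\mH$, and even over the image of one local factor of $\mH$. So if the kernel of a family in $\mH$ lies in a maximal ideal containing $\varpi$, then some integral member reduces to that ideal. For an eigensystem $\sigma$ occurring in $\mS$ we write $\sigma_z$ for its twist by $z^{d}$.

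By \cite[II.2.4]{MW}, the square-integrable part of $\mA_G$ is the orthogonal sum of the cusp forms and finitely many \emph{Eisenstein components}. Each component belongs to a cuspidal representation of a proper Levi subgroup, taken up to twist and conjugacy. It is killed by the kernel of the corresponding family. The same holds for $\mA_M$.

\subsection{Galois representations}
We use the following theorem of V.~Lafforgue \cite[Th\'eor\`eme 0.1]{Laf18}. For the integrality see \cite[Theorem 4.8]{BHKT}.

\begin{thm}
To every integral eigensystem $\tau$ on $L$ one can attach a continuous homomorphism $\rho_\tau:\Gamma\to\hat L(\ov\Z_\ell)$, semisimple over $\ov\Q_\ell$, such that for all $v\notin S$ the semisimple part of $\rho_\tau(\Fr_v)$ is the Satake parameter of $\tau$ at $v$.
\end{thm}

We say that two homomorphisms $\Gamma\to\hat L(\ov k)$ have \emph{the same $\hat L$-classes} if their values at each element of $\Gamma$ have conjugate semisimple parts.

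For the rest of the paper fix an eigensystem $\sigma_0$ occurring in $\mS$ and a unit $z_0\in\Oo^\times$. Put $\pi=(\sigma_0)_{z_0}$, and let $\ov\rho$ be the reduction of $\rho_\pi$.

\begin{assumption}\label{ass}
(a) No continuous homomorphism from $\Gamma$ to a proper Levi subgroup of $\hat M(\ov k)$ has the same $\hat M$-classes as $\ov\rho$.

(b) There is $\gamma\in\Gamma$ such that $\varepsilon=\ov\rho(\gamma)$ is central in $\hat M$ and $\alpha^\vee(\varepsilon)$ has order greater than $b$. If $S=\emptyset$, we also require that neither the cyclotomic character nor its inverse is a constituent of $r\circ\ov\rho$.
\end{assumption}

For $M=\GL_n$, condition (a) says that $\ov\rho$ is absolutely irreducible. Condition (b) replaces the requirement in \cite{BD} that the prime be large. It implies that $r\circ\ov\rho$ has no trivial constituent. Since $\hat G$ is simply connected, it also implies that the centralizer of $\varepsilon$ in $\hat G$ is $\hat M$.

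\section{Completed Hecke algebras}\label{sec3}

Let $\fm\subset\mH$ be the kernel of $\pi$ modulo $\varpi$. In this section we determine the Eisenstein series congruent to $\pi$. We then show that, after completion at $\fm$, every Hecke operator on $M$ comes from one on $G$.

\subsection{The Eisenstein series belonging to $\fm$}
Let $n_0$ be the order of $\varepsilon$, which is prime to $\ell$. We also write $\varepsilon$ for its Teichm\"uller lift. By (b), the $\omega_\beta(\varepsilon)$-eigenspace of $\varepsilon$ in $V_\beta$ is exactly $V^0_\beta$. So for any point $x$ of $\hat M$ over an $\Oo$-algebra,
\begin{equation}\label{idem}
\tr(x\mid V^0_\beta)=\frac1{n_0}\sum_{j=1}^{n_0}\omega_\beta(\varepsilon)^{-j}\tr(x\varepsilon^j\mid V_\beta).
\end{equation}

\begin{lemma}\label{sep}
Let $L$ be a standard Levi subgroup, possibly $G$. Let $\rho':\Gamma\to\hat L(\ov k)$ be semisimple, with the same $\hat G$-classes as $\ov\rho$. After conjugating the pair $(\hat L,\rho')$ by an element of $\hat L(\ov k)$ and then by an element of $W$, we have $\hat L\supset\hat M$, and $\rho'$ takes values in $\hat M(\ov k)$ and has the same $\hat M$-classes as $\ov\rho$.
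\end{lemma}

\begin{proof}
The group $\rho'(\ker\ov\rho)$ is a normal unipotent subgroup of $\rho'(\Gamma)$. By \cite{BT} it lies in the unipotent radical of a parabolic subgroup of $\hat L$ that contains $\rho'(\Gamma)$. As $\rho'$ is semisimple, it is trivial. So $\rho'$ factors through the image of $\ov\rho$.

It follows that $\rho'(\gamma)$ is central in $\rho'(\Gamma)$ and has order prime to $\ell$. Conjugate it into $\hat T$ inside $\hat L$. It is then $W$-conjugate to $\varepsilon$, so we may assume that $\rho'(\gamma)=\varepsilon$. Now $\rho'$ takes values in $\hat L\cap\hat M$, which is a Levi subgroup of $\hat M$. By \eqref{idem} it has the same $\hat M$-classes as $\ov\rho$. By (a), $\hat L\cap\hat M=\hat M$.
\end{proof}

Let $\Sigma$ be the set of eigensystems in $\mS$ that are congruent to $\sigma_0$ on $\mH_M$. Let $\Sigma^*\supset\Sigma$ be the set of eigensystems $\sigma$ in $\mS$ such that $\sigma_z\equiv\pi$ on $\mH$ for some unit $z$. Let $Y$ be the finite set of pairs $(\sigma,\ov z)\in\Sigma^*\times k^\times$ that arise in this way, and put $y_0=(\sigma_0,\ov z_0)$.

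Let $\nu\in\{1,2\}$ be the order of $N_G(M)/M$. The group $\mu_m$ acts on $\Sigma^*\times\mathbf G_m$ by $(\sigma,z)\mapsto(\sigma_\zeta,\zeta^{-1}z)$.

If $\nu=2$, represent the nontrivial class by an element $w\in G(F)$ that preserves the pinning of $M$. Conjugation by $w$ inverts $\xi$ and $a$, and it interchanges $r$ and $r^\vee$. It preserves $\psi|_{U_M(\A)}$. It therefore preserves $K_M$ and $\psi_K$, which are determined by the conductors of $\psi$. So it acts on $\mS$, and we obtain a further symmetry $(\sigma,z)\mapsto(\sigma^w,z^{-1})$.

These maps define an action of a group $D$ of order $\nu m$, which is prime to $\ell$. The action does not change $\sigma_z|_\mH$.

\begin{cor}\label{orbits}
\textup{(i)} There is $t_0\in\mH\smallsetminus\fm$ which kills every Eisenstein component of $\mA_G$ that is not induced from $\Sigma^*$.

\textup{(ii)} Every element of $Y$ is $D$-conjugate to $(\sigma,\ov z_0)$ for some $\sigma\in\Sigma$.
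\end{cor}

\begin{proof}
Suppose that the kernel of a family on a proper Levi subgroup $L$ lies in $\fm$. Then some integral member $\tau$ is congruent to $\pi$ on $\mH$. By the Chebotarev theorem and Lemma \ref{sep}, an element of $W$ carries $L$ to $M$ and carries $\tau$ to an eigensystem congruent to $\pi$ on $\mH_M$. A representation induced from $M$ contributes to $\mA_G$ only if the inducing representation is a twist of one occurring in $\mS$; see Lemma \ref{whit}(i) below. Hence the kernels of the other components do not lie in $\fm$, and (i) follows.

For (ii), after applying $w$ we may assume that $\sigma_z\equiv\pi$ on $\mH_M$. Evaluating at translation by $a$ gives $z^m\equiv z_0^m$. So $z\equiv\zeta z_0$ for some $\zeta\in\mu_m$, and then $\sigma_\zeta\in\Sigma$.
\end{proof}

\subsection{Lifting Hecke operators from $M$ to $G$}
Let $\mH^*$ be the image of $\mH$ in $\prod_{\sigma\in\Sigma^*}\Oo[z^{\pm1}]$. It is Noetherian, and the product is finite over it. For $y=(\sigma,\ov z)\in\Sigma^*\times k^\times$, let $\Oo_y$ be the completion of the factor indexed by $\sigma$ at the point $\ov z$. The $\fm$-adic completion $\hat\mH$ of $\mH^*$ is a closed subring of $\prod_{y\in Y}\Oo_y$. For $y=(\sigma,\ov z_0)$ we write $\Oo_y=\Oo[[X]]$, where $z=z_0(1+X)$. Finally, let $\T_\Sigma$ be the image of $\mH_M$ in $\prod_{\sigma\in\Sigma}\Oo$.

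\begin{prop}\label{dense}
The image $R$ of $\hat\mH$ in $\prod_{\sigma\in\Sigma}\Oo[[X]]$ is $\T_\Sigma[[X]]$.
\end{prop}

\begin{proof}
Clearly $R\subset\T_\Sigma[[X]]$. View $\xi$ as a central cocharacter of $\hat M$. For $\sigma\in\Sigma$ define
\[
\rho_{\sigma,z}:\Gamma\to\hat M(\Oo[[X]]),\qquad g\mapsto\rho_\sigma(g)\,\xi(z^{\deg g}).
\]
By the Chebotarev theorem, the closed subring $R$ contains $(\tr(\rho_{\sigma,z}(g)\mid V_\beta))_\sigma$ for all $g\in\Gamma$ and $\beta\in\Delta$.

Replace $\gamma$ by its prime-to-$\ell$ part, which does not change $\varepsilon$. The reduction of $\rho_{\sigma,z}(\gamma)$ is then semisimple and conjugate in $\hat M$ to the central element $\varepsilon$, so it equals $\varepsilon$. The kernel of reduction is a pro-$\ell$ group, so $\rho_{\sigma,z}(\gamma)=\varepsilon$ exactly.

By \eqref{idem}, $R$ contains the traces of all $\rho_{\sigma,z}(g)$ on the $V^0_\beta$. Hence it contains $(\sigma_z(h))_\sigma$ for every $h\in\mH_M$. Taking for $h$ the translation by $a$ gives $z^m\in R$. Since $\ell\nmid m$, we get $X\in R$. If $h$ is supported on $d=j$, then $\sigma(h)=z^{-j}\sigma_z(h)$. Therefore $\T_\Sigma\subset R$.
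\end{proof}

\section{Poincar\'e series}\label{sec4}

\subsection{Definition and basic properties}
Adelic quotients of unipotent groups are given volume one. For $f\in\mA_G$ put
\[
\mW_f(g)=\int_{U(F)\bs U(\A)}f(ug)\psi(u)^{-1}\,du,\qquad \mW(f)=\mW_f(1).
\]
This integral is a finite sum divided by a power of $p$. It therefore makes sense for functions with values in $\Oo$ or in $k$, and so do constant terms. We use the same notation on $M$.

Let $\varphi$ be the function supported on $U(\A)K$ with $\varphi(u\kappa)=\psi(u)\psi_K(\kappa)$. Define
\[
\mP_G(g)=\sum_{\delta\in U(F)\bs G(F)}\varphi(\delta g).
\]
Since $U(F)\bs U(\A)K$ is compact, $\mP_G$ is a compactly supported element of $\mA_G$ with values in $\Z[\mu_p]$. In particular
\begin{equation}\label{integral}
\mW(t\mP_G)\in\Oo\qquad\text{for all }t\in\mH.
\end{equation}
Unfolding gives
\begin{equation}\label{unfold}
\langle f,\mP_G\rangle=c_G\,\mW(f)\quad(f\in\mA_G),\qquad c_G=\vol(K)/\vol(U(\A)\cap K).
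\end{equation}
Define $\mP_M\in\mA_M$ and $c_M$ in the same way, summing also over $a^\Z$.

For an eigensystem $\sigma$ in $\mS$, let $\mu_\sigma$ be the value of $\mW$ on the orthogonal projection of $\mP_M$ to the $\sigma$-eigenspace of $\mS$. Thus
\begin{equation}\label{weight}
\mu_\sigma=c_M\sum_f|\mW(f)|^2,
\end{equation}
where $f$ runs over an orthonormal basis of that eigenspace. The number $\mu_\sigma$ is unchanged by the symmetries in $D$. We define $\mu_\Pi$ in the same way for a cuspidal eigensystem $\Pi$ in $\mA_G$. An eigensystem is called \emph{generic} if this number is nonzero.

\begin{definition}
Suppose that $\sigma_0$ is generic. Let $\eta$ generate the ideal of $\Oo$ formed by the numbers $\sigma_0(h)$, where $h\in\T_\Sigma$ satisfies $\sigma(h)=0$ for all $\sigma\in\Sigma\smallsetminus\{\sigma_0\}$. Put
\[
e(\pi)=\max\bigl(0,\val(\eta\,\mu_{\sigma_0})\bigr).
\]
\end{definition}

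Both $\eta$ and $1/\mu_{\sigma_0}$ are expected to be given by the adjoint $L$-value of $\sigma_0$ (cf.\ \cite{Hida}, \cite{LM}). So one expects that $e(\pi)=0$.

\subsection{Levi subgroups of type $A$}

\begin{prop}\label{typeA}
Suppose that $M/Z\cong\prod_i\PGL_{n_i}$. If $S=\emptyset$, suppose also that $\ell\nmid\#M(k_v)$ for some place $v$. Then $\sigma_0$ is generic and $e(\pi)=0$.
\end{prop}

We first prove a $q$-expansion principle. It holds equally with $\psi^{-1}$ in place of $\psi$.

\begin{lemma}\label{qexp}
Let $M$ be as in the proposition. Let $g:M(F)a^\Z\bs M(\A)\to k$ be a cuspidal function which transforms by $\psi_K$ under $K_M$ and is an eigenfunction for $\mH_M$. If $\mW(g)=0$, then $g=0$.
\end{lemma}

\begin{proof}
At $v\notin S$, a spherical Whittaker function is determined by its values at the dominant cocharacters $\lambda$. Applying the Hecke operator attached to $\lambda$ and evaluating at $1$ gives a power of $p$ times the value at $\lambda$, plus a combination of values at smaller cocharacters. By induction, $\mW_g$ vanishes on $M(\A^S)$. Since $Z(\A)=Z(F)Z(\A^S)(Z(\A)\cap K_M)$, it vanishes on $U_M(\A)Z(\A)M(\A^S)K_M$.

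Let $M_1\subset M$ be the Levi subgroup obtained by deleting the last node from each component of the Dynkin diagram. Then $M_1/Z=\prod_i\GL_{n_i-1}$. The Fourier expansion of Piatetski-Shapiro and Shalika \cite{Shal} reads
\[
g(x)=\sum_{\delta\in Z(F)(U\cap M_1)(F)\bs M_1(F)}\mW_g(\delta x).
\]
Its proof uses only Fourier inversion on elementary abelian $p$-groups, so it is valid over $k$.

Take $x\in M(\A^S)$ and suppose that $\mW_g(\delta x)\ne0$. For $v\in S$ write $\delta_v=uys\kappa$, with $u\in U_M(F_v)$, $y\in T(F_v)$, $s\in W_{M_1}$ and $\kappa\in K_M$.

Suppose that $s\neq1$. In some factor, $s$ is a nontrivial permutation that fixes $n_i$. Let $j$ be the largest index that it moves, and let $\beta=e_j-e_{j+1}$. Then $s\beta$ is positive and not simple. So $\psi_K$ is nontrivial on $U_\beta(O_v)$, while $\psi$ is trivial on the conjugate of this group by $ys$. This forces $\mW_g(\delta x)=0$, a contradiction.

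Hence $s=1$. The same comparison of characters now gives $\beta(y)\equiv1$ modulo the maximal ideal of $O_v$ for all simple roots $\beta$ of $M$. That is, $y\in Z(F_v)(T(F_v)\cap K_v)$. This holds for every $v\in S$, which contradicts the first paragraph.

So $g$ vanishes on $M(F)M(\A^S)K_M$. By weak approximation this set is $M(\A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeA}]
Let $\mC\subset\mA_M$ be the module of compactly supported $\Oo$-valued functions. Each finite group $M(F)\cap xK_Mx^{-1}$ embeds in $K_v\cap M(F_v)$ for every $v$, so its order is prime to $\ell$. Consequently integration, with $\vol(K_M)=1$, identifies $\operatorname{Hom}(\mC,k)$ with the space of all $k$-valued functions on $M(F)a^\Z\bs M(\A)$ that transform by $\psi_K^{-1}$.

Let $\fn\subset\mH_M$ be the kernel of $\sigma_0$ modulo $\varpi$. Let $\mS_\Sigma\subset\mS$ be the sum of the eigenspaces belonging to $\Sigma$. By (a), no family on a proper Levi subgroup of $M$ has its kernel inside $\fn$. So there is $h_0\in\mH_M\smallsetminus\fn$ which kills the orthogonal complement of $\mS_\Sigma$. It acts invertibly on the finite free $\Oo$-module $\mC_\Sigma=\mC\cap\mS_\Sigma$. Hence the orthogonal projection $\operatorname{pr}$ onto $\mS_\Sigma$ maps $\mC$ onto $\mC_\Sigma$, and $\mC_\Sigma$ is a direct summand of $\mC$ which spans $\mS_\Sigma$.

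We claim that $\mC_\Sigma=\T_\Sigma\operatorname{pr}(\mP_M)$. If not, Nakayama's lemma gives a nonzero functional $\mC_\Sigma\to k$ that kills $\fn\mC_\Sigma$ and $\operatorname{pr}(\mP_M)$. Its composite with $\operatorname{pr}$ is a nonzero $k$-valued eigenfunction $g$. Each value of a constant term of $g$ is the pairing of $g$ with an element of $\mC$ that is orthogonal to all cusp forms. So $g$ is cuspidal. Its Whittaker coefficient at $1$ is, up to a power of $p$, its pairing with $\mP_M$, which is zero. This contradicts Lemma \ref{qexp} and proves the claim.

Since $\T_\Sigma$ acts faithfully, $\mC_\Sigma$ is free of rank one over it. Choose a $\sigma_0$-eigenform $f\in\mC_\Sigma\smallsetminus\varpi\mC_\Sigma$, and write $f=h\operatorname{pr}(\mP_M)$. Then $\sigma(h)=0$ for $\sigma\ne\sigma_0$, and $\mW(f)=\sigma_0(h)\mu_{\sigma_0}$. By Lemma \ref{qexp}, applied to $f$ modulo $\varpi$, this number is a unit.
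\end{proof}

\section{Eisenstein series and the inner product formula}\label{sec5}

\subsection{$L$-functions}
For $\sigma\in\Sigma^*$ put
\[
L^+_\sigma(z)=L^S(1,\sigma_z,r),\qquad L^-_\sigma(z)=L^S(1,\sigma_z,r^\vee).
\]
These Euler products are power series in $z$ and in $z^{-1}$ respectively.

\begin{lemma}\label{Lfun}
\textup{(i)} $L^\pm_\sigma(z)$ is a quotient of products of factors $1-cz^{\pm1}$ with $c\in\Oo^\times$.

\textup{(ii)} The zeros of $L^+_\sigma$ in $\C^\times$ satisfy $|z|>1$, and those of $L^-_\sigma$ satisfy $|z|<1$. On $|z|=1$ the two functions are complex conjugate.

\textup{(iii)} Both $L^\pm_{\sigma_0}$ lie in $\Oo_{y_0}=\Oo[[X]]$.
\end{lemma}

\begin{proof}
Let $V=r_i\circ\rho_\sigma$, regarded as a lisse sheaf, and let $H^j_c$ be its compactly supported cohomology on $(C\smallsetminus S)_{\ov\F_q}$. By Grothendieck's formula, the factor of $L^+_\sigma$ belonging to $r_i$ is
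\[
\prod_{j=0}^2\det\bigl(1-q^{-1}z^{i\langle\xi,\alpha^\vee\rangle}\Fr\mid H^j_c\bigr)^{(-1)^{j+1}}.
\]
The same holds for $L^-_\sigma$, with $V^\vee$ and $z^{-1}$. The eigenvalues of $\Fr$ are $\ell$-adic units. This gives (i).

By (a) and Corollary \ref{orbits}, $\rho_\sigma$ lies in no proper Levi subgroup of $\hat M$. So the connected center of the Zariski closure of its image is central in $\hat M$. It is in fact trivial, because the central character of $\sigma$ has finite order. Therefore every irreducible constituent of $V$ has determinant of finite order. By \cite[Th\'eor\`eme VII.6]{Laf02} such a sheaf is pure of weight zero. By \cite[3.3.4]{Del} the eigenvalues on $H^1_c$ then have absolute value at most $q^{1/2}$. This gives (ii).

For (iii) we check that the denominators are units at $z=z_0$. If a factor coming from $H^2_c$ were not a unit, then $r\circ\ov\rho$ would have a trivial constituent. The group $H^0_c$ vanishes unless $S=\emptyset$. In that case a non-unit factor would make the cyclotomic character or its inverse a constituent of $r\circ\ov\rho$. Both possibilities are excluded by (b).
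\end{proof}

\subsection{Whittaker coefficients of Eisenstein series}
Give $M(\A)\cap G^0$ volume one. Define the measure on $G(\A)=N^-(\A)M(\A)G^0$ by the Iwasawa decomposition, using the probability measure on $G^0$.

Consider functions $\Phi$ on $N^-(\A)M(F)\bs G(\A)$ such that, for each $g$, the function $x\mapsto\delta_Q(x)^{-1/2}\Phi(xg)$ is a cusp form on $M(F)a^\Z\bs M(\A)$. Their norm is obtained by integrating over this quotient and over $g\in G^0$. Let $\mathcal I$ be the space of those $\Phi$ that transform by $\psi_K$ under $K$. Extend $d$ to $G(\A)$ by the Iwasawa decomposition, and put
\[
\Eis(\Phi,z)(g)=\sum_{\delta\in Q(F)\bs G(F)}\Phi(\delta g)z^{d(\delta g)}.
\]
This series converges for large $|z|$ and is rational in $z$. The following is Shahidi's computation \cite{Shah} at our level.

\begin{lemma}\label{whit}
\textup{(i)} The map $\Phi\mapsto f=\delta_Q^{-1/2}\Phi|_{M(\A)}$ is an isomorphism $\mathcal I\to\mS$. One has $\|\Phi\|^2=\theta\|f\|^2$, where $c_G/\theta c_M$ is a power of $p$.

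\textup{(ii)} If $f$ has eigensystem $\sigma\in\Sigma^*$, then
\[
\mW(\Eis(\Phi,z))=\vol(N(\A)\cap G^0)\,\mW(f)/L^-_\sigma(z).
\]
\end{lemma}

\begin{proof}
Let $s\in W$. If no simple root is sent by $s$ to a root of $N^-$, then $sUs^{-1}\subset P$, so $s\in W_M$. Thus for $s\notin W_M$ a nondegenerate character of $U$ is nontrivial on $U\cap s^{-1}N^-s$.

Apply this over $k_v$ for $v\in S$. It shows that $\Phi$ is supported on $Q(\A)K$, and this gives the isomorphism in (i). The constant $\theta$ is the proportion of $G^0$ occupied by $(Q(\A)\cap G^0)K$, namely
\[
\theta=\prod_{v\in S}\frac{\#Q(k_v)\,\#N(k_v)}{\#G(k_v)}.
\]
Compact open subgroups of unipotent adelic groups have volume a power of $p$. So, up to powers of $p$, we have $c_G=\prod_{v\in S}\#G(k_v)^{-1}$ and $c_M=\prod_{v\in S}\#M(k_v)^{-1}$. This proves (i).

The same observation over $F$ shows that only the open cell $Q(F)U(F)$ contributes to the Whittaker coefficient. For large $|z|$ we therefore have
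\[
\mW(\Eis(\Phi,z))=\int_{N(\A)}\int_{U_M(F)\bs U_M(\A)}\Phi(un)z^{d(n)}\psi(un)^{-1}\,du\,dn .
\]
At $v\in S$ the integrand is supported on $N(F_v)\cap Q(F_v)K_v=N(O_v)$, and it is constant there. At $v\notin S$ the formula of Casselman and Shalika \cite[Theorem 5.4]{CS} evaluates the local integral as $\vol(N(O_v))L_v(1,\sigma_z,r^\vee)^{-1}$. This proves (ii).
\end{proof}

\subsection{The inner product formula}

\begin{thm}\label{kuz}
There is a unit $u\in\Oo^\times$ such that for every $t\in t_0\mH$,
\[
\mW(t\mP_G)=\sum_\Pi\mu_\Pi\,\Pi(t)+u\sum_{\sigma\in\Sigma^*}\frac1{2\pi i}\oint_{|z|=1}\frac{\mu_\sigma\,\sigma_z(t)}{L^+_\sigma(z)L^-_\sigma(z)}\,\frac{dz}z .
\]
Here $\Pi$ runs over the cuspidal eigensystems in $\mA_G$.
\end{thm}

\begin{proof}
By \eqref{unfold} the left side is $\langle t\mP_G,\mP_G\rangle/c_G$. We decompose this inner product. The cusp forms give the first sum. By Corollary \ref{orbits}(i), the only other components that contribute are those induced from $\Sigma^*$.

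As $M$ is maximal, the spectral theorem \cite[VI.2.1]{MW} splits these components into two parts. The discrete part is spanned by residues of the series $\Eis(\Phi,z)$ at poles with $|z|>1$. By Lemmas \ref{Lfun}(ii) and \ref{whit}(ii), $\mW(\Eis(\Phi,z))$ is holomorphic in this region. So the discrete part is orthogonal to $\mP_G$.

For compactly supported $f_1,f_2\in\mA_G$, the continuous part contributes
\[
\frac1\nu\sum_\Phi\frac1{2\pi i}\oint_{|z|=1}\langle f_1,\Eis(\Phi,z)\rangle\,\langle\Eis(\Phi,z),f_2\rangle\,\frac{dz}z
\]
to $\langle f_1,f_2\rangle$. Here $\Phi$ runs over an orthonormal eigenbasis of the $\Sigma^*$-part of $\mathcal I$. For $f_1=t\mP_G$ and $f_2=\mP_G$, the integrand is $c_G^2\,\sigma_z(t)\,|\mW(\Eis(\Phi,z))|^2$. Lemmas \ref{Lfun}(ii) and \ref{whit}, together with \eqref{weight}, give the stated formula with
\[
u=\nu^{-1}\vol(N(\A)\cap G^0)^2\,c_G/\theta c_M .
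\]
This is $\nu^{-1}$ times a power of $p$, hence a unit.
\end{proof}

\section{Congruence}\label{sec6}

\subsection{Residues}
Let $y=(\sigma,\ov z)\in\Sigma^*\times k^\times$ and $f\in\Oo_y$. Let $\Res^\pm_y(f)$ be the sum of the residues of
\[
\frac{f}{L^+_\sigma L^-_\sigma}\,\frac{dz}z
\]
at those zeros of $L^\pm_\sigma$ that reduce to $\ov z$.

\begin{lemma}\label{res}
\textup{(i)} For $f\in\Oo[z^{\pm1}]$,
\[
\frac1{2\pi i}\oint_{|z|=1}\frac{f}{L^+_\sigma L^-_\sigma}\frac{dz}z\equiv\sum_{\ov z\in k^\times}\Res^-_{(\sigma,\ov z)}(f)\pmod\Oo .
\]

\textup{(ii)} For $f\in\Oo_y$ one has $\Res^+_y(f)+\Res^-_y(f)\in\Oo$.

\textup{(iii)} The functional $\Res^-_y$ takes values in $\Oo$ on some open ideal of $\Oo_y$.

\textup{(iv)} Let $f\in\Oo[[X]]$. If $\Res^-_{y_0}(fg)\in\Oo$ for all $g\in\Oo[[X]]$, then $f$ lies in the ideal $(L^+_{\sigma_0},L^-_{\sigma_0})$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lfun}(ii), the poles inside the circle are $z=0$ and the zeros of $L^-_\sigma$. By Lemma \ref{Lfun}(i), the expansion of the integrand at $0$ lies in $\Oo((z))$. This gives (i).

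Write $\Oo_y=\Oo[[X]]$. By Lemma \ref{Lfun}(i) the differential has the form $f\phi\,dX/P^+P^-$. Here $\phi\in\Oo[[X]]$, and $P^\pm$ is the distinguished polynomial whose roots are the zeros of $L^\pm_\sigma$ reducing to $\ov z$. By Lemma \ref{Lfun}(ii), $P^+$ and $P^-$ have no common root.

For any distinguished polynomial $P_0$, the sum of the residues of $g\,dX/P_0$ is the coefficient of $X^{\deg P_0-1}$ in the remainder of $g$ modulo $P_0$. This gives (ii). It also shows that the residue defines a perfect pairing on $\Oo[X]/P^-$. The polynomial $P^+$ becomes invertible in this ring once $\varpi$ is inverted. So (iii) holds with the ideal $(\varpi^j,P^-)$ for large $j$.

Finally let $y=y_0$. By the proof of Lemma \ref{Lfun}(iii), $L^\pm_{\sigma_0}$ is $P^\pm$ times a unit, and $\phi$ is a unit. By perfectness, the hypothesis of (iv) says that $f/P^+$ lies in $\Oo[X]/P^-$. Hence $f\in(P^+,P^-)$.
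\end{proof}

\subsection{The Eisenstein ideal}
Let $\T$ be the image of $\mH$ in $\prod_\Pi\Oo$, where $\Pi$ runs over the generic cuspidal eigensystems in $\mA_G$. The \emph{Eisenstein ideal} $I_\pi\subset\T$ is the image of the kernel of $\pi:\mH\to\Oo$. We can now prove the main result.

\begin{thm}\label{main}
Let $G$ be a split adjoint group over $F$, let $M$ be a maximal Levi subgroup, and let $\ell\nmid p\,\#W$. Let $\pi=(\sigma_0)_{z_0}$ be an integral twist of a generic eigensystem in $\mS$, and suppose that it satisfies Assumption \ref{ass}. Put
\[
n=\min\bigl(\val L^S(1,\pi,r),\ \val L^S(1,\pi,r^\vee)\bigr).
\]
Then
\[
\length_\Oo\T/I_\pi\ge n-e(\pi).
\]
If $e(\pi)=0$, then $t\mapsto(\sigma_0)_z(t)$ even induces a surjection
\[
\T\to\Oo[[X]]/(L^+_{\sigma_0},L^-_{\sigma_0}).
\]
\end{thm}

\begin{proof}
Let $t\in\mH$ map to zero in $\T$. We shall show that
\begin{equation}\label{goal}
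\varpi^{e(\pi)}(\sigma_0)_z(t)\in(L^+_{\sigma_0},L^-_{\sigma_0})\subset\Oo[[X]].
\end{equation}
Setting $X=0$ then gives $\val\pi(t)\ge n-e(\pi)$. Since $\T/I_\pi$ is the quotient of $\Oo$ by all such $\pi(t)$, the inequality follows. The last assertion follows from \eqref{goal} and Proposition \ref{dense}.

Let $\fa\subset\mH^*$ be the ideal of those $t'$ with $\mu_\sigma\sigma_z(t')\in\Oo[z^{\pm1}]$ for all $\sigma\in\Sigma^*$. For $t'\in\fa$ and $y=(\sigma,\ov z)\in\Sigma^*\times k^\times$ put
\[
J_y(t')=\Res^-_y\bigl(\mu_\sigma\,\sigma_z(t_0tt')\bigr)\bmod\Oo .
\]
Apply Theorem \ref{kuz} to $t_0tt'$. The left side is integral by \eqref{integral}, and the cuspidal sum vanishes by the choice of $t$. By Lemma \ref{res}(i),
\[
\sum_yJ_y(t')=0\qquad\text{for all }t'\in\fa .
\]

Let $\fm_y$ be the maximal ideal of $\mH^*$ below $y$. It is the image of $\fm$ exactly when $y\in Y$. By Lemma \ref{res}(iii), $J_y$ vanishes on $\fm_y^j\fa$ for large $j$. The Chinese remainder theorem and continuity therefore give
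\begin{equation}\label{local}
\sum_{y\in Y}J_y(t')=0\qquad\text{for all }t'\in\fa\hat\mH .
\end{equation}
The ideal $\fa$ is the kernel of a map of finite $\mH^*$-modules, and completion is exact. So $\fa\hat\mH$ consists of those $t'\in\hat\mH$ with $\mu_\sigma t'_y\in\Oo_y$ for all $y=(\sigma,\ov z)\in Y$.

Next, $J_y$ depends only on the $D$-orbit of $y$. Indeed, $\mu_\sigma$, $\sigma_z|_\mH$ and $L^+_\sigma L^-_\sigma$ are all $D$-invariant. The group $\mu_m$ preserves $L^-$ and $dz/z$. The element $w$ interchanges $L^+$ with $L^-$ and changes the sign of $dz/z$. It thus replaces $\Res^-$ by $-\Res^+$, which is the same modulo $\Oo$ by Lemma \ref{res}(ii).

Choose $h\in\T_\Sigma$ with $\sigma(h)=0$ for all $\sigma\in\Sigma\smallsetminus\{\sigma_0\}$ and $\mu_{\sigma_0}\sigma_0(h)=\varpi^{e(\pi)}$. Let $g\in\Oo[[X]]$. By Proposition \ref{dense} there is $t'\in\hat\mH$ whose image in $\T_\Sigma[[X]]$ is $hg$. By Corollary \ref{orbits}(ii), $t'$ lies in $\fa\hat\mH$, and $t'_y=0$ unless $y$ is in the orbit of $y_0$. This orbit has order prime to $\ell$. So \eqref{local} gives $J_{y_0}(t')=0$, that is,
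\[
\Res^-_{y_0}\bigl(\varpi^{e(\pi)}(\sigma_0)_z(t_0t)\,g\bigr)\in\Oo .
\]
This holds for every $g$, and $(\sigma_0)_z(t_0)$ is a unit in $\Oo[[X]]$. Lemma \ref{res}(iv) now gives \eqref{goal}.
\end{proof}

\begin{cor}\label{exists}
Let $M$ and $\ell$ be as in Proposition \ref{typeA}, and let $\pi$ satisfy Assumption \ref{ass}. Then $\length_\Oo\T/I_\pi\ge n$. In particular, suppose that
\[
L^S(1,\pi,r)\equiv L^S(1,\pi,r^\vee)\equiv0 .
\]
Then there is a globally generic cuspidal representation $\Pi$ of $G(\A)$, unramified outside $S$ and of depth zero at $S$, with $\Pi(t)\equiv\pi(t)$ for all $t\in\mH$.
\end{cor}

\begin{proof}
The inequality follows from Theorem \ref{main} and Proposition \ref{typeA}. If $n>0$, then $\fm$ contains the kernel of $\mH\to\T$. It therefore contains the kernel of one of the generic eigensystems $\Pi$.
\end{proof}

\subsection{The analogue of Harder's conjecture}
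Let $E/F$ be a semistable elliptic curve with at least one place of split multiplicative reduction, and let $S$ be its set of bad places. Write $a_v=a_v(E)$, and let $\zeta^S$ be the zeta function of $C\smallsetminus S$. Let $\ell\ge5$ be a prime different from $p$ such that the image of $\Gamma$ on $E[\ell]$ contains $\SL_2(\F_\ell)$.

\begin{cor}\label{examples}
\textup{(i)} Suppose that $q^6\not\equiv1\pmod\ell$ and that $\ell$ divides $L^S(E,3)\zeta^S(4)$. Then there is a generic cuspidal representation $\Pi$ of $\PGSp_4(\A)$, unramified outside $S$, such that
\[
\Pi(T_v)\equiv1+q_va_v+q_v^3\qquad(v\notin S).
\]
Here $T_v$ is the Hecke operator whose Satake transform is $q_v^{3/2}$ times the four-dimensional character of $\hat G$.

\textup{(ii)} Suppose that $q^5$ has order greater than $4$ modulo $\ell$ and that $\ell$ divides $L^S(\Sym^3E,5)\zeta^S(6)$. Then there is a generic cuspidal representation $\Pi$ of $G_2(\A)$, unramified outside $S$, such that
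\[
\Pi(T_v)\equiv(1+q_v^5)a_v+q_v^2a_v^2-q_v^3\qquad(v\notin S).
\]
Here $T_v$ is the Hecke operator whose Satake transform is $q_v^3$ times the seven-dimensional character of $\hat G$.

In both cases the length of $\T/I_\pi$ is at least the valuation of the stated $L$-value.
\end{cor}

\begin{proof}
Let $\pi_E$ be the cuspidal representation of $\PGL_2(\A)$ with parameter $\rho_E=H^1(E)(1/2)$. At each $v\in S$ it is an unramified twist of the Steinberg representation, so it has a vector of our level. The group $\SL_2(\F_\ell)$ is perfect, so there is $\gamma\in\Gamma$ of degree two with $\ov\rho_E(\gamma)=1$.

For (i) take $M=\GL_1\times\PGL_2$ and $\pi=\chi\boxtimes\pi_E$, with $\chi=|\cdot|^{3/2}$. Then $r\circ\rho_\pi=\chi\rho_E\oplus\chi^2$, $b=2$ and $\alpha^\vee(\varepsilon)=q^{-3}$. The two $L$-values are
\[
L^S(E,3)\zeta^S(4)\qquad\text{and}\qquad L^S(E,0)\zeta^S(-2).
\]

For (ii) take the Levi subgroup $M=\GL_2$ containing the long simple root, and $\pi=\pi_E\otimes(\chi\circ\det)$ with $\chi=|\cdot|^{5/2}$. Then $r\circ\rho_\pi=\chi\Sym^3\rho_E\oplus\chi^2$, $b=4$ and $\alpha^\vee(\varepsilon)=q^{-5}$. The seven-dimensional representation restricts to $\chi\rho_E\oplus\Sym^2\rho_E\oplus\chi^{-1}\rho_E$. The two $L$-values are
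\[
L^S(\Sym^3E,5)\zeta^S(6)\qquad\text{and}\qquad L^S(\Sym^3E,0)\zeta^S(-4).
\]

In both cases Assumption \ref{ass} holds. The complete $L$-functions of $E$ and $\Sym^3E$ are polynomials in $q^{-s}$. Removing the Euler factor at a split multiplicative place multiplies them by $1-q_v^{-s}$. So the second $L$-value is zero in both cases, and Corollary \ref{exists} applies.
\end{proof}

\section{The converse}\label{sec7}

We now show that neither $L$-value can be omitted. The argument is a form of Ribet's \cite{Rib}. It works for arbitrary $M$, and we keep Assumption \ref{ass}.

\begin{prop}\label{converse}
Let $\Pi$ be a cuspidal eigensystem on $G$, unramified outside $S$ and congruent to $\pi$ on $\mH$. Suppose that $\rho_\Pi$ lies in no proper parabolic subgroup of $\hat G$. Then
\[
L^S(1,\pi,r)\equiv L^S(1,\pi,r^\vee)\equiv0 .
\]
\end{prop}

\begin{proof}
Enlarge $\Oo$ and conjugate $\rho_\Pi$ by the value of a suitable cocharacter at a small fractional power of $\varpi$. In this way we may assume that $\rho_\Pi$ takes values in $\hat G(\Oo)$ and has semisimple reduction $\rho'$. By Lemma \ref{sep} we may assume further that $\rho'$ takes values in $\hat M(k)$ and has the same $\hat M$-classes as $\ov\rho$.

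Then $\Gamma$ fixes the base point of $(\hat G/\hat P)(k)$. Let $V$ be the tangent space at this point. Its dual $V^\vee$ has the same constituents as $r\circ\ov\rho$.

Suppose that $L^S(1,\pi,r)$ is a unit. As in Lemma \ref{Lfun}(iii), $q$ is not an eigenvalue of Frobenius on the geometric groups $H^0_c(V^\vee)$ and $H^2_c(V^\vee)$. By Grothendieck's formula modulo $\varpi$, it is not an eigenvalue on $H^1_c(V^\vee)$ either. By Poincar\'e duality, $1$ is not an eigenvalue on the geometric groups $H^0(V)$ and $H^1(V)$. Hence $H^1(\Gamma,V)=0$.

This group contains the obstruction to lifting a $\Gamma$-fixed point of $\hat G/\hat P$ from $\Oo/\varpi^j$ to $\Oo/\varpi^{j+1}$. So the base point lifts to a fixed point over $\Oo$, contrary to the hypothesis on $\rho_\Pi$. The same argument with the opposite parabolic treats $L^S(1,\pi,r^\vee)$.
\end{proof}

For $G=\PGL_n$ the hypothesis on $\rho_\Pi$ always holds, by \cite{Laf02}. For this group the criterion of Corollary \ref{exists} is therefore necessary as well as sufficient.

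\begin{thebibliography}{99}
\bibitem{ACIKY} H. Atobe, M. Chida, T. Ibukiyama, H. Katsurada, T. Yamauchi, \emph{Harder's conjecture I}, J. Math. Soc. Japan 75 (2023).
\bibitem{BD} J. Bergstr\"om, N. Dummigan, \emph{Eisenstein congruences for split reductive groups}, Selecta Math. 22 (2016).
\bibitem{BDM} J. Bergstr\"om, N. Dummigan, T. M\'egarban\'e, \emph{Eisenstein congruences for $\mathrm{SO}(4,3)$, $\mathrm{SO}(4,4)$, spinor and triple product $L$-values}, Exp. Math. 27 (2018).
\bibitem{BFG} J. Bergstr\"om, C. Faber, G. van der Geer, \emph{Siegel modular forms of degree three and the cohomology of local systems}, Selecta Math. 20 (2014).
\bibitem{BHKT} G. B\"ockle, M. Harris, C. Khare, J. Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).
\bibitem{BT} A. Borel, J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).
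\bibitem{CS} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II: the Whittaker function}, Compositio Math. 41 (1980).
\bibitem{CL} G. Chenevier, J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{FKP} N. Fakhruddin, C. Khare, S. Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022).
\bibitem{Har74} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
\bibitem{Har08} G. Harder, \emph{A congruence between a Siegel and an elliptic modular form}, in: The 1-2-3 of modular forms, Springer, 2008.
\bibitem{Hida} H. Hida, \emph{Congruences of cusp forms and special values of their zeta functions}, Invent. Math. 63 (1981).
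\bibitem{Klo} K. Klosin, \emph{The Maass space for $\mathrm U(2,2)$ and the Bloch--Kato conjecture for the symmetric square motive of a modular form}, J. Math. Soc. Japan 67 (2015).
\bibitem{Laf02} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{Laf18} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem{LM} E. Lapid, Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).
\bibitem{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{Pal} A. P\'al, \emph{On the Eisenstein ideal of Drinfeld modular curves}, Int. J. Number Theory 3 (2007).
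\bibitem{PW} M. Papikian, F.-T. Wei, \emph{The Eisenstein ideal and Jacquet--Langlands isogeny over function fields}, Doc. Math. 20 (2015).
\bibitem{Rib} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem{Shah} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem{Shal} J. Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. 100 (1974).
\end{thebibliography}

\end{document}
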